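\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{{\bf R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\As}{{\mathbb A}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}{Definition}

\title[Higher integrability in convex cones]{Higher integrability for PDE-constrained measures with values in a convex cone}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

\section{Introduction}

The purpose of this paper is to prove a conjecture of Guerra, Rai\c{t}\u{a} and Schrecker on the integrability of vector measures which satisfy a linear PDE and take values in a convex cone.

Let $V$ and $W$ be finite-dimensional real inner product spaces, and let $d\ge2$. By an {\it operator of order} $k\ge1$ on $\R^d$ we mean
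$$
\A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha,
$$
where the $A_\alpha:V\to W$ are linear maps. Its symbol and its {\it wave cone} are
$$
\As(\xi)=\sum_{|\alpha|=k}\xi^\alpha A_\alpha,\qquad
\Lambda_\A=\bigcup_{\xi\in\R^d\setminus\{0\}}\ker\As(\xi).
$$
Suppose that $\mu$ is a $V$-valued measure and that $\A\mu$ is also a measure. De Philippis and Rindler \cite{DR} showed that the polar $d\mu/d|\mu|$ belongs to $\Lambda_\A$ almost everywhere with respect to the singular part of $|\mu|$. Thus $\mu$ is an $L^1$ function if its polar stays in a cone $K$ with $K\cap\Lambda_\A=\{0\}$. The question is whether it is better than $L^1$.

Arroyo-Rabasa, De Philippis, Hirsch, Rindler and Skorobogatova \cite{ADHRS} obtained the $L^p$ estimates of elliptic theory when $K$ is convex and sufficiently close to a subspace which meets $\Lambda_\A$ trivially. Guerra, Rai\c{t}\u{a} and Schrecker \cite{GRS} showed that wider cones need not have this full range of exponents. They conjectured that every closed convex cone with $K\cap\Lambda_\A=\{0\}$ nevertheless gives an $L^p$ estimate for some $p>1$; see \cite[Conjecture 1.1]{GRS}, as quoted in the introduction of \cite{ADHRS}. This is known for certain operators and cones with special structure, such as divergence-free positive definite matrix fields \cite{Serre,GRS}.

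Recently Gennaioli and Rindler \cite[Theorem 1.9]{GR} proved equi-integrability, with no restriction on the aperture, for first order operators of constant rank and cones which contain no line. Their techniques are developed in \cite{DGPR}, again for first order operators, into mass bounds and higher integrability of the density on sets of $\sigma$-finite Hausdorff measure. We prove the conjecture for operators of every order, with no rank hypothesis, and for all closed convex cones. We obtain it from a stronger, scale invariant inequality, and we also prove a multilinear version.

\paragraph{\bf Cones.}

From now on a {\it cone} is a closed convex cone with vertex $0$. It is {\it pointed} if $K\cap(-K)=\{0\}$. A measure $\mu$ is {\it $K$-valued} if $d\mu/d|\mu|\in K$ holds $|\mu|$-almost everywhere. Three elementary remarks will be useful.\\
{\bf (i)} Multiplication by a nonnegative test function, and convolution with one, preserve the class of $K$-valued measures.\\
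{\bf (ii)} If $K$ is pointed, there is a linear functional $\ell$ with $|v|\le\ell(v)$ on $K$. Hence for $K$-valued functions $u$ and measurable sets $S$,
\begin{equation}\label{nocancel}
\int_S|u|\lesssim\Big|\int_S u\Big|,
\end{equation}
and similarly for measures.\\
{\bf (iii)} If $\xi\neq0$ and $0\ne v\in K\cap\ker\As(\xi)$, then $v$ times surface measure on $\xi^\perp$ is a singular $K$-valued solution of $\A\mu=0$. So the hypothesis $K\cap\Lambda_\A=\{0\}$ is necessary for any $L^p$ estimate.

\begin{definition}\label{D:joint}
For $1\le j\le J$, let $\A_j$ be an operator acting on $V_j$-valued functions, and let $K_j\subset V_j$ be a cone. The pairs $(\A_j,K_j)$ are {\it jointly elliptic} if, for every $\xi\ne0$ and every choice of nonzero vectors $v_j\in K_j$, at least one of the vectors $\As_j(\xi)v_j$ is nonzero.
\end{definition}

For $J=1$ this says that $K\cap\Lambda_\A=\{0\}$.

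\paragraph{\bf A concave substitute for mass.}

Christ and Erdo\u{g}an \cite{CE} localize a set ${\mathcal F}\subset\R$ to a shortest dyadic interval $I$ with $|I\cap{\mathcal F}|\ge c|I|^\eta|{\mathcal F}|$, where $\eta$ is small. The extremal choice gives information at other scales. They use this information in a local estimate, and then sum the local estimates by H\"older's inequality. The device is a form of the two-ends reduction of Wolff \cite{Wolff} and of Tao and Wright \cite{TW}.

Our proof follows this plan with two changes. The interval is replaced by a finite family of cubes. The mass is replaced by the function $\Phi$ of the next lemma, which increases when pieces pointing in different directions are merged. An extremal family then has a nearly constant direction throughout much larger cubes, and there the equation is nearly elliptic. The exponent $\eta$, which is a loss in \cite{CE}, becomes our gain of integrability.

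\begin{lemma}\label{L:phi}
Let $K_1,\dots,K_J$ be pointed cones. There is a function $\Phi\ge0$ on $K_1\times\dots\times K_J$ such that, whenever $v=(v_1,\dots,v_J)$ is a finite sum of elements $v^i$ of this product,\\
(i) $\Phi(v)\sim\prod_j|v_j|^{1/J}$,\\
(ii) $\Phi(v)\ge\sum_i\Phi(v^i)$,\\
(iii) if $\Phi(v)>0$ and the numbers $\tau_i=\Phi(v^i)/\Phi(v)$ satisfy $\sum_i\tau_i\ge1-\eps$, then
$$
\sum_i|v^i_j-\tau_iv_j|\lesssim\eps^{1/2}|v_j|,\qquad 1\le j\le J.
$$
\end{lemma}

\noindent We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Constants may depend on the operators, cones, Lebesgue exponents and domains, but never on the functions or measures being estimated. The lemma is proved in \S\ref{S:phi}.

\paragraph{\bf Statement of results.}

Throughout, $\Omega'\Subset\Omega$ are open subsets of $\R^d$. Our first theorem is the conjecture.

\begin{theorem}\label{T:main}
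Let $\A$ be an operator of any order, and let $K$ be a closed convex cone with $K\cap\Lambda_\A=\{0\}$. There exists $p_0=p_0(\A,K)>1$ with the following property. If $\mu$ is a finite $K$-valued measure on $\Omega$ and $\A\mu$ is a finite measure, then for $1<p<p_0$ the measure $\mu$ has a density in $L^p(\Omega')$, and
$$
\|\mu\|_{L^p(\Omega')}\lesssim|\mu|(\Omega)+|\A\mu|(\Omega).
$$
\end{theorem}

Let $T_\A=(-\Delta)^{-k/2}\A$. This is a Calder\'on--Zygmund operator, and it is bounded below on $L^p$, $1<p<\infty$, only if $\Lambda_\A=\{0\}$. For $p$ near $1$, however, it is bounded below on $K$-valued functions.

\begin{theorem}\label{T:global}
Let $\A$ and $K$ be as in Theorem~\ref{T:main}. There exists $p_0=p_0(\A,K)>1$ such that for $1<p<p_0$ and all $u\in L^p(\R^d;V)$,
$$
\|u\|_p\lesssim\|T_\A u\|_p+\|\dist(u,K)\|_p.
$$
\end{theorem}

Given vector measures $\mu_1,\dots,\mu_J$, we denote by $\prod_j|\mu_j|^{1/J}$ the measure $\prod_j(d|\mu_j|/d\lambda)^{1/J}\lambda$, where $\lambda=\sum_j|\mu_j|$.

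\begin{theorem}\label{T:multi}
Let $(\A_j,K_j)$, $1\le j\le J$, be jointly elliptic, with each $K_j$ pointed. There exists $p_0>1$, depending only on these pairs, such that if $\mu_j$ is a finite $K_j$-valued measure on $\Omega$ and $\A_j\mu_j$ is a finite measure for each $j$, then for $1<p<p_0$,
$$
\Big\|\prod_j|\mu_j|^{1/J}\Big\|_{L^p(\Omega')}
\lesssim\prod_j\big(|\mu_j|(\Omega)+|\A_j\mu_j|(\Omega)\big)^{1/J}.
$$
\end{theorem}

Here each $\mu_j$ may be singular. The basic example is $J=d$ and $\A_j=\dv$, with cones $K_j\subset\R^d$ such that any choice of nonzero vectors $v_j\in K_j$ is a basis. Taking $\mu_j$ to be a superposition of curves with tangents in $K_j$, one obtains an inequality of multilinear Kakeya type for Lipschitz curves, with no smallness condition on the cones. See \cite{BO} for the plane and \cite{Guth,BW} for narrow cones. Related results on decompositions of sets of small measure have been announced by Cs\"ornyei and Jones.

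In \S\ref{S:sharp} we show that $p_0$ in Theorem~\ref{T:main} may have to be arbitrarily close to $1$, even for gradients in the plane.

\section{A quantitative account of \cite{DR}.}\label{S:local}

The argument of De Philippis and Rindler rests on the observation that if $v\notin\Lambda_\A$, then $\rho\mapsto\A(\rho v)$ is elliptic on scalar functions. Together with the weak type $(1,1)$ inequality and the positivity of $\rho$, this prevents a solution whose direction is close to $v$ from concentrating. We need a version in which only the averages of the solution over certain small sets are known to point in the direction $v$, and we give the proof in full.

Cubes are closed, with sides parallel to the axes. We write $r(Q)$ for the side length of $Q$, and $aQ$ for its concentric dilate. For $F=(F_\alpha)_{|\alpha|=k}$ put $\dv^kF=\sum_\alpha\partial^\alpha F_\alpha$. The Fourier transform is normalized so that $\partial_j$ has symbol $i\xi_j$, and we fix an even function $\zeta\in C_c^\infty(\R^d)$ which equals $1$ near $0$. The facts about multipliers and their kernels used below can be found in \cite{Stein}.

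\begin{lemma}\label{L:local}
Let $\A$ have order $k$, let $\Sigma\subset V\setminus\Lambda_\A$ be compact, and let $v\in\Sigma$. Let $u$ and $F$ be bounded measurable functions with $\A u=\dv^kF$, and let $P$ be a cube. Let $S\supset4P$ be a bounded set, partitioned into measurable sets $S_0,S_1,\dots,S_m$. For $i\ge1$ let $Q_i\supset S_i$ be a cube with center $x_i$, and let $\tau_i\ge0$, with $\sum_{i\ge1}\tau_i\le1$. Assume that
\begin{gather}
\int_S|u|\le C_0,\qquad\sum_{i\ge1}|Q_i|\le\eps|P|,\label{h1}\\
\int_{S_0}|u|+\int_{4P}|F|+\sum_{i\ge1}\Big|\int_{S_i}u-\tau_iv\Big|\le\eps.\label{h2}
\end{gather}
Then
$$
\sum_{i:\,x_i\in P}\tau_i\le C\eps^\gamma,\qquad\gamma=\frac1{2d(d+1)},
$$
where $C$ depends only on $\A$, $\Sigma$ and $C_0$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Translating, and applying the same $L^1$-preserving dilation to $u$ and $F$, we may also assume that $P$ is the unit cube centered at $0$. For $i\ge1$ set $v^i=\int_{S_i}u$ and $\varphi_i=|Q_i|^{-1}\chi_{Q_i}$. Define $\rho=\sum_{i\ge1}\tau_i\varphi_i$. Then $u\chi_S=\rho v+h+\sum_{i\ge1}b_i$, where
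$$
h=u\chi_{S_0}+\sum_{i\ge1}(v^i-\tau_iv)\varphi_i,\qquad
b_i=u\chi_{S_i}-v^i\varphi_i.
$$
We have $\|h\|_1\le\eps$ and $\sum\|b_i\|_1\le2C_0$. Each $b_i$ is supported in $Q_i$ and has integral zero.

Let $E$ be the Fourier multiplier operator with symbol
$$
z\longmapsto i^{-k}(1-\zeta(\xi))\,\frac{z\cdot\As(\xi)v}{|\As(\xi)v|^2}.
$$
This is a symbol of order $-k$, uniformly in $v\in\Sigma$, and $E\A(\rho v)=\rho-\zeta(D)\rho$. Put $g=\A(u\chi_S)-\dv^k(F\chi_{4P})$. Then $\rho=G_1+G_2$ in $L^2$, where
$$
G_1=E\dv^k(F\chi_{4P})-E\A h-\sum_iE\A b_i,\qquad
G_2=\zeta(D)\rho+Eg.
$$
The distribution $g$ vanishes in the interior of $4P$, and it is a sum of derivatives of order $k$ of functions with $L^1$ norm $O(1)$. The kernel of $E$ is smooth away from the origin, with uniform bounds. Since also $\|\rho\|_1\le1$, the function $G_2$ is smooth on $3P$, and
\begin{equation}\label{lip}
|\nabla G_2|\lesssim1\quad\text{on }3P.
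\end{equation}

The operators $E\dv^k$ and $E\A$ have symbols of order zero. So they are of weak type $(1,1)$, and the gradients of their kernels are $O(|x|^{-d-1})$. Let $a=\eps^{-1/(d+1)}$ and $Z=\bigcup_i aQ_i$. Then $|Z|\le a^d\eps=a^{-1}$, and the cancellation of $b_i$ gives
$$
\int_{\R^d\setminus Z}\sum_i|E\A b_i|\lesssim a^{-1}\sum_i\|b_i\|_1\lesssim a^{-1}.
$$
Apply Chebyshev's inequality to this term of $G_1$, and the weak type inequality to the other two. Outside a set of measure $O(a^{-1/2})$ we then have both $\rho=0$ and $|G_1|\le a^{-1/2}$, and therefore $|G_2|\le a^{-1/2}$. Every point of $3P$ is within $O(a^{-1/(2d)})$ of a point of $3P$ where this holds. By \eqref{lip},
\begin{equation}\label{G2}
|G_2|\lesssim a^{-1/(2d)}=\eps^\gamma\quad\text{on }3P.
\end{equation}

Fix a smooth $\psi$ supported in $3P$, with $0\le\psi\le1$ and $\psi=1$ on $2P$. The transposes of $E\dv^k$ and $E\A$ map $\psi$ to functions with $C^1$ norm $O(1)$. Since $r(Q_i)\le\eps^{1/d}$, a second use of the cancellation of $b_i$ yields
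$$
\Big|\int\psi G_1\Big|\lesssim\eps+\sum_ir(Q_i)\|b_i\|_1\lesssim\eps^{1/d}.
$$
If $x_i\in P$ then $Q_i\subset2P$. As $\rho\ge0$, we conclude from this and \eqref{G2} that
$\sum_{x_i\in P}\tau_i\le\int\psi\rho\lesssim\eps^\gamma$.
\end{proof}

\section{Proofs of Theorems~\ref{T:main}, \ref{T:global} and \ref{T:multi}.}

All three theorems follow from an estimate for integrals over sets. The suprema below are taken over measurable sets of finite measure.

\begin{prop}\label{P:key}
Let $(\A_j,K_j)$, $1\le j\le J$, be jointly elliptic, with $K_j$ pointed and $\A_j$ of order $k_j$. There exist $\eta_0\in(0,1)$ and $C<\infty$ with the following property. Let $u_j\in C_c^\infty(\R^d;K_j)$, and suppose that $\A_ju_j=\dv^{k_j}F_j$ with $F_j$ bounded. Then for all $0<\eta\le\eta_0$ and $t>0$,
\begin{equation}\label{key}
\sup_{|U|\ge t}|U|^{-\eta}\int_U\prod_j|u_j|^{1/J}\le C\sup_{|U|\ge t}|U|^{-\eta}\Psi(U),
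\end{equation}
where
$$
\Psi(U)=\sum_j\Big(\int_U|F_j|\cdot\prod_{l\ne j}\int_U|u_l|\Big)^{1/J}.
$$
\end{prop}

\begin{proof}
Let $k=\max k_j$. Replacing $\A_j$ by $\nabla^{k-k_j}\A_j$ does not change the kernel of its symbol, and increases $|F_j|$ by at most a constant factor. So we may assume that all the orders equal $k$. Let $\A$ be the direct sum of the $\A_j$, and let $u=(u_1,\dots,u_J)$. By joint ellipticity, the compact set
$$
\Sigma=\{(v_1,\dots,v_J):v_j\in K_j,\ |v_j|=1\}
$$
is disjoint from $\Lambda_\A$.

Let $\eps\in(0,1)$ be a constant, depending only on the operators and cones, which will be fixed below. Define $M$ and $\eta_0$ by
\begin{equation}\label{param}
M=12\cdot15^d\eps^{-1},\qquad(6^dM^2)^{\eta_0}=1+M^{-1}.
\end{equation}
Until $\eps$ is fixed, implicit constants are independent of $\eps$, $M$ and $\eta$.

\smallskip
{\it The extremal choice.} A {\it configuration} $\Sc$ is a finite family of pairs $(S_i,Q_i)$, where the $S_i$ are disjoint measurable sets and $Q_i\supset S_i$ is a cube. The cubes may overlap. With $v^i=\int_{S_i}u$ and $\Phi$ as in Lemma~\ref{L:phi}, define the weight and the size of $\Sc$ by
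$$
\wt(\Sc)=\sum_i\Phi(v^i),\qquad|\Sc|=\max\Big(t,\sum_i|Q_i|\Big).
$$
Let $N$ be the least constant such that
\begin{equation}\label{N}
\wt(\Sc)\le N|\Sc|^\eta\quad\text{for every configuration }\Sc.
\end{equation}
It is finite, because $\wt(\Sc)\le\Phi(\int u)$ and $|\Sc|\ge t$.

A set $U$ with $|U|\ge t$ can be covered by countably many cubes $Q_i$ of total volume at most $2|U|$, and then partitioned into sets $S_i\subset Q_i$. By H\"older's inequality, \eqref{nocancel} and Lemma~\ref{L:phi}(i), we have $\int_{S_i}\prod_j|u_j|^{1/J}\lesssim\Phi(v^i)$. Applying \eqref{N} to finite subfamilies, we see that the left side of \eqref{key} is $\lesssim N$. It remains to bound $N$, which we may assume to be positive.

Choose $\Sc$ with $\wt(\Sc)\ge(1-M^{-1})N|\Sc|^\eta$, and set
$$
s=|\Sc|,\qquad w=Ns^\eta,\qquad\theta=\frac{w}{M^2s}.
$$
The pairs with $\Phi(v^i)<M\theta|Q_i|$ have total weight at most $w/M$, and we discard them. From now on $i$ runs over the remaining pairs. Let $x_i$ be the center of $Q_i$, and let $\nu=\sum_i\Phi(v^i)\delta_{x_i}$. Then
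\begin{equation}\label{heavy}
\Phi(v^i)\ge M\theta|Q_i|,\qquad(1-2M^{-1})w\le\nu(\R^d)\le w.
\end{equation}

\smallskip
{\it Localization.} For each $i$ take the largest cube $P$ centered at $x_i$ with $\nu(P)\ge\theta|P|$. It exists because $\nu$ is finite and has an atom at $x_i$. By maximality,
\begin{equation}\label{maximal}
\nu(P)=\theta|P|,\qquad\nu(aP)\le\theta|aP|\quad\text{for all }a\ge1.
\end{equation}
By Vitali's lemma we can select cubes $P_n$ among these so that the $5P_n$ are disjoint and the $15P_n$ cover all the points $x_i$. From \eqref{heavy} and \eqref{maximal},
\begin{equation}\label{vitali}
\sum_n|P_n|\le w/\theta=M^2s,\qquad\sum_n\nu(P_n)\ge\tfrac12\,15^{-d}w.
\end{equation}

Let $I_n=\{i:Q_i\cap4P_n\ne\emptyset\}$. We claim that $r(Q_i)\le r(P_n)/2$ for $i\in I_n$. Otherwise $x_i$ would lie in the cube concentric with $P_n$ of side $9r(Q_i)$. Then \eqref{heavy} and \eqref{maximal} would give $M\theta|Q_i|\le9^d\theta|Q_i|$, contrary to \eqref{param}. Hence $Q_i\subset5P_n$ for $i\in I_n$. In particular the sets $I_n$ are disjoint, and
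\begin{equation}\label{smallvol}
\sum_{i\in I_n}|Q_i|\le\frac{\nu(5P_n)}{M\theta}\le\frac{5^d}{M}|P_n|\le\eps|P_n|.
\end{equation}

We now construct a competitor for \eqref{N}. Put
$$
Y_n=4P_n\cup\bigcup_{i\in I_n}S_i,\qquad
D_n=\Phi\Big(\int_{Y_n}u\Big)-\sum_{i\in I_n}\Phi(v^i).
$$
By Lemma~\ref{L:phi}(ii), $D_n\ge0$. The pairs $(Y_n,5P_n)$, together with the pairs $(S_i,Q_i)$ for which $i\notin\bigcup I_n$, form a configuration. Its weight is $\nu(\R^d)+\sum D_n$, and its size is at most $s+5^dM^2s\le6^dM^2s$. By \eqref{N} and \eqref{param} its weight is at most $(1+M^{-1})w$. Therefore
$$
\sum_nD_n\le3w/M.
$$
Call $n$ {\it good} if $D_n\le\eps\nu(P_n)$. The other indices contribute at most $3w/(M\eps)=\frac14\,15^{-d}w$ to the second sum in \eqref{vitali}. Thus
\begin{equation}\label{good}
\sum_{n\text{ good}}\nu(P_n)\ge\tfrac14\,15^{-d}w.
\end{equation}

\smallskip
{\it The local estimate.} Fix a good $n$, and let $v=\int_{Y_n}u$. Since $x_i\in P_n$ implies $i\in I_n$,
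\begin{equation}\label{Phiv}
0<\nu(P_n)\le\Phi(v)\le\nu(5P_n)+D_n\le6^d\nu(P_n).
\end{equation}
In particular every component $v_j$ is nonzero. We claim that, if $\eps$ is small enough,
\begin{equation}\label{claim}
\int_{4P_n}|F_j|>\eps|v_j|\quad\text{for at least one }j.
\end{equation}

Suppose that this fails. Let $S_0=Y_n\setminus\bigcup_{i\in I_n}S_i$ and $v^0=\int_{S_0}u$. For $i\in I_n\cup\{0\}$ let $\tau_i=\Phi(v^i)/\Phi(v)$. These numbers have sum at most $1$, while
$$
\sum_{i\in I_n}\tau_i=1-D_n/\Phi(v)\ge1-\eps.
$$
Hence $\tau_0\le\eps$. Normalize each component by setting
$$
\tilde u_j=u_j/|v_j|,\qquad\tilde F_j=F_j/|v_j|,\qquad\tilde v_j=v_j/|v_j|.
$$
Then $\A\tilde u=\dv^k\tilde F$ and $\tilde v\in\Sigma$. We have $\int_{Y_n}|\tilde u|\lesssim1$ by \eqref{nocancel}, and $\int_{4P_n}|\tilde F|\le J\eps$ by assumption. Lemma~\ref{L:phi}(iii) gives
$$
\sum_{i\in I_n\cup\{0\}}\Big|\int_{S_i}\tilde u-\tau_i\tilde v\Big|\lesssim\eps^{1/2}.
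$$
The term $i=0$, together with \eqref{nocancel} and $\tau_0\le\eps$, shows that $\int_{S_0}|\tilde u|\lesssim\eps^{1/2}$. In view of \eqref{smallvol}, Lemma~\ref{L:local} applies with $P=P_n$ and $S=Y_n$, and with $C\eps^{1/2}$ in place of $\eps$. Combining it with \eqref{Phiv}, we find
$$
6^{-d}\le\frac{\nu(P_n)}{\Phi(v)}=\sum_{i:\,x_i\in P_n}\tau_i\lesssim\eps^{\gamma/2}.
$$
We now fix $\eps$ so small that this is impossible. This proves \eqref{claim}.

\smallskip
{\it Summation.} By \eqref{claim} and Lemma~\ref{L:phi}(i), every good $n$ satisfies
$$
\nu(P_n)\le\Phi(v)\lesssim\prod_j|v_j|^{1/J}\lesssim\Psi(5P_n).
$$
By \eqref{vitali} there is a set $U\supset\bigcup5P_n$ with $|U|=5^dM^2s\ge t$. The cubes $5P_n$ are disjoint, so \eqref{good} and H\"older's inequality yield
$$
Ns^\eta=w\lesssim\sum_n\Psi(5P_n)\le\Psi(U).
$$
Finally $|U|^\eta\le2s^\eta$ by \eqref{param}. Thus $N\lesssim|U|^{-\eta}\Psi(U)$, and \eqref{key} follows.
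\end{proof}

For $u\in C_c^\infty(\R^d;V)$ there is always a suitable $F$. Define it by
$$
\widehat{F_\alpha}(\xi)=\frac{k!}{\alpha!}\,\frac{(-i\xi)^\alpha}{|\xi|^k}\,\widehat{T_\A u}(\xi).
$$
It is bounded, since its Fourier transform is integrable. By the multinomial theorem and Mikhlin's theorem,
\begin{equation}\label{F}
\A u=\dv^kF,\qquad\|F\|_p\lesssim\|T_\A u\|_p\quad(1<p<\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:global}]
Suppose first that $K$ is pointed and $u\in C_c^\infty(\R^d;K)$. Write $f^{**}(t)=t^{-1}\sup_{|U|=t}\int_U|f|$. By Hardy's inequality, $\|f^{**}\|_{L^p(0,\infty)}\sim\|f\|_p$ for $p>1$. Apply Proposition~\ref{P:key} with $J=1$ and $\eta=\eta_0$, and put $\beta=1-\eta_0$. This gives
$$
t^\beta u^{**}(t)\lesssim\sup_{s\ge t}s^\beta F^{**}(s).
$$
Since $F^{**}(s)\le2F^{**}(r)$ for $s\le r\le2s$, it follows that
$$
u^{**}(t)^p\lesssim t^{-\beta p}\int_t^\infty r^{\beta p}F^{**}(r)^p\,\frac{dr}r.
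$$
For $1<p<1/\beta$ we integrate in $t$, and use Fubini's theorem and \eqref{F}, to obtain
\begin{equation}\label{cone}
\|u\|_p\lesssim\|T_\A u\|_p.
\end{equation}

Next suppose that the subspace $L=K\cap(-K)$ is nontrivial. Then $K=K'+L$, where $K'=K\cap L^\perp$ is pointed. For $\xi\ne0$ the restriction $B(\xi)$ of $\As(\xi)$ to $L$ is injective. As in \cite{VS}, consider the homogeneous polynomial
$$
H(\xi)=\det\big(B(\xi)^*B(\xi)\big)I-B(\xi)\operatorname{adj}\big(B(\xi)^*B(\xi)\big)B(\xi)^*.
$$
For $\xi\ne0$ it is a positive multiple of the orthogonal projection onto $(\As(\xi)L)^\perp$. Let $\A'$ be the operator with symbol $H(\xi)\As(\xi)$. If $v\in K'\cap\Lambda_{\A'}$, then $\As(\xi)(v-l)=0$ for some $\xi\ne0$ and $l\in L$. Since $v-l\in K$, this forces $v=l$, and hence $v=0$. So the pointed case applies to $(\A',K')$.

Write $u\in C_c^\infty(\R^d;K)$ as $u'+u''$, with values in $K'$ and $L$ respectively. Since $\A'u''=0$, \eqref{cone} and Mikhlin's theorem give, for $p>1$ in the range belonging to $(\A',K')$,
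$$
\|u'\|_p\lesssim\|T_{\A'}u'\|_p=\|T_{\A'}u\|_p\lesssim\|T_\A u\|_p.
$$
Mikhlin's theorem also applies to $|\xi|^k(B^*B)^{-1}B^*$, whence
$$
\|u''\|_p\lesssim\|T_\A u''\|_p\lesssim\|T_\A u\|_p+\|u'\|_p.
$$
Thus \eqref{cone} holds for every cone in the theorem.

By truncation and mollification, \eqref{cone} extends to all $u\in L^p(\R^d;K)$. For a general $u\in L^p(\R^d;V)$, apply it to $\pi\circ u$, where $\pi$ is the nearest point projection onto $K$. Since $|u-\pi\circ u|=\dist(u,K)$ and $T_\A$ is bounded on $L^p$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $\psi\in C_c^\infty(\Omega)$ with $0\le\psi\le1$ and $\psi=1$ on $\Omega'$. Let $\phi_\delta$, $0<\delta<1$, be a standard nonnegative mollifier. Then $u^\delta=\phi_\delta*(\psi\mu)$ belongs to $C_c^\infty(\R^d;K)$. We claim that, uniformly in $\delta$,
\begin{equation}\label{cutoff}
\|T_\A u^\delta\|_q\lesssim|\mu|(\Omega)+|\A\mu|(\Omega),\qquad1<q<\tfrac d{d-1}.
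\end{equation}
By Leibniz' rule, $\A(\psi\mu)=\sum_{|\alpha|\le k-1}\partial^\alpha\lambda_\alpha$, where the $\lambda_\alpha$ are measures whose masses are controlled by the right side of \eqref{cutoff}. Hence
$$
T_\A u^\delta=T_\A\zeta(D)u^\delta+\sum_{|\alpha|\le k-1}(1-\zeta(D))(-\Delta)^{-k/2}\partial^\alpha(\phi_\delta*\lambda_\alpha).
$$
In the first term, $\zeta(D)$ maps $L^1$ to $L^q$, and $T_\A$ is bounded on $L^q$. The operators in the sum have symbols of order at most $-1$. Their kernels are $O(|x|^{1-d})$ and decay rapidly, so they belong to $L^q$. This proves \eqref{cutoff}.

Let $p_0$ be the smaller of $d/(d-1)$ and the exponent in Theorem~\ref{T:global}. For $1<p<p_0$, that theorem bounds $\|u^\delta\|_p$ by a constant times the right side of \eqref{cutoff}. Since $u^\delta\to\psi\mu$ in the sense of distributions, $\psi\mu$ belongs to $L^p$ and obeys the same bound.
\end{proof}

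\begin{proof}[Proof of Theorem~\ref{T:multi}]
By homogeneity we may assume that $|\mu_j|(\Omega)+|\A_j\mu_j|(\Omega)=1$ for each $j$. Let $u_j=\phi_\delta*(\psi\mu_j)$ as above, and let $F_j$ be given by \eqref{F}. Choose $q\in(1,d/(d-1))$ so close to $1$ that $\eta=(1-1/q)/J$ is at most $\eta_0$. We have $\|u_j\|_1\le1$, and $\|F_j\|_q\lesssim1$ by \eqref{cutoff}, whose proof used no ellipticity. Thus $\Psi(U)\lesssim|U|^\eta$ for every $U$, and Proposition~\ref{P:key} gives
$$
\int_U\prod_j|u_j|^{1/J}\lesssim|U|^\eta.
$$
So $\prod_j|u_j|^{1/J}$ is bounded in weak $L^{p_0}$ uniformly in $\delta$, where $p_0=1/(1-\eta)$. It is supported in a fixed bounded set, and is therefore uniformly bounded in $L^p$ for $p<p_0$. By H\"older's inequality and \eqref{nocancel},
$$
\phi_\delta*\Big(\psi\prod_j|\mu_j|^{1/J}\Big)\le\prod_j\big(\phi_\delta*(\psi|\mu_j|)\big)^{1/J}\lesssim\prod_j|u_j|^{1/J}.
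$$
Letting $\delta\to0$ completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{L:phi}}\label{S:phi}

We begin with $J=1$. Let $\ell$ be a linear functional with $|v|\le\ell(v)$ on $K$, and define $\Phi(0)=0$ and
$$
\Phi(v)=2\ell(v)-\frac{|v|^2}{\ell(v)},\qquad v\in K\setminus\{0\}.
$$
Then $\ell\le\Phi\le2\ell$, which is (i). The gradient of this expression is bounded on $K\setminus\{0\}$, so $\Phi$ is Lipschitz on $K$.

For (ii) and (iii) we may omit the terms with $v^i=0$ and assume that $\ell(v)=1$. The numbers $s_i=\ell(v^i)$ are then positive, with sum $1$. The variance identity familiar from energy increment arguments, followed by the Cauchy--Schwarz inequality, gives
$$
\Phi(v)-\sum_i\Phi(v^i)=\sum_i\frac{|v^i|^2}{s_i}-|v|^2
=\sum_i\frac{|v^i-s_iv|^2}{s_i}\ge\Big(\sum_i|v^i-s_iv|\Big)^2.
$$
This proves (ii). Under the hypothesis of (iii) the left side is at most $2\eps$, so $\sum|v^i-s_iv|\le(2\eps)^{1/2}$. Since $\Phi$ is Lipschitz and $\Phi(v)\ge1$,
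$$
\sum_i|\tau_i-s_i|\le\sum_i|\Phi(v^i)-\Phi(s_iv)|\lesssim\eps^{1/2}.
$$
As $|v|\sim1$, these two bounds imply (iii).

For general $J$, let $\Phi_j$ be the function just constructed for $K_j$, and put $\Phi(v)=\prod_j\Phi_j(v_j)^{1/J}$. Then (i) is clear, and (ii) follows from the case $J=1$ and H\"older's inequality.

To prove (iii), let $a_{ij}=\Phi_j(v^i_j)/\Phi_j(v_j)$. Then $\sum_ia_{ij}\le1$ for each $j$, and $\tau_i$ is the geometric mean of $a_{i1},\dots,a_{iJ}$. Let $\bar a_i$, $M_i$ and $m_i$ be the arithmetic mean, the maximum and the minimum of these $J$ numbers. We have $1-\eps\le\sum\tau_i\le\sum\bar a_i\le1$. Hence $\sum_ia_{ij}\ge1-J\eps$ for each $j$, and the case $J=1$ gives
\begin{equation}\label{each}
\sum_i|v^i_j-a_{ij}v_j|\lesssim\eps^{1/2}|v_j|.
\end{equation}
Replacing $M_i$ and $m_i$ by two copies of $\sqrt{M_im_i}$ leaves the geometric mean unchanged, and lowers the arithmetic mean by $J^{-1}(\sqrt{M_i}-\sqrt{m_i})^2$. Consequently
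$$
\sum_i(\sqrt{M_i}-\sqrt{m_i})^2\le J\sum_i(\bar a_i-\tau_i)\le J\eps.
$$
Since $\sum M_i\le J$, the Cauchy--Schwarz inequality now shows that
$$
\sum_i|a_{ij}-\tau_i|\le\sum_i(M_i-m_i)\le2J\eps^{1/2}.
$$
Together with \eqref{each}, this proves (iii).
\qed

\section{On the exponent $p_0$}\label{S:sharp}

Neither of the standing assumptions on $K$ can be dropped from Theorem~\ref{T:main}. Without convexity there are the examples of \cite{AFS}, which are discussed in \cite{ADHRS}. Without closedness, take $\A=\operatorname{curl}$ acting on the rows of a matrix field, so that $\Lambda_\A$ consists of the matrices of rank at most one. If $g''$ is any nonnegative integrable function, then the Hessian of $g(x_1)+|x|^2$ is curl-free and positive definite, and it is no more integrable than $g''$.

One might still hope for a lower bound on $p_0$ in terms of $d$ and $k$, such as the exponent $d/(d-1)$ of \cite{Serre}. There is none.

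\begin{prop}
For every $p>1$ there exist an integer $n$, a pointed cone $K\subset\R^{n\times2}$ containing no matrix of rank one, and a map $f\in W^{1,1}_{\rm loc}(\R^2;\R^n)$, such that $\nabla f\in K$ almost everywhere and $\nabla f\notin L^p_{\rm loc}$.
\end{prop}

The example is a staircase laminate in the sense of Faraco \cite{Faraco}. Recall that a {\it laminate of finite order} with barycenter $X$ is a probability measure obtained from $\delta_X$ by finitely many splittings
$$
\delta_{\kappa Y+(1-\kappa)Z}\longmapsto\kappa\delta_Y+(1-\kappa)\delta_Z,\qquad
\operatorname{rank}(Y-Z)=1,\quad0<\kappa<1.
$$
We use the following fact \cite[Lemma 3.2]{MS}. Let $\sum c_l\delta_{Y_l}$ be such a laminate, with the $Y_l$ distinct, and let $\delta>0$ be small. Then there is a Lipschitz map on the unit square $Q$, equal to $Xx$ on $\partial Q$, whose gradient is within $\delta$ of $Y_l$ on a set of measure $c_l$, for each $l$.

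\begin{proof}
Choose $n\ge4$ with $n/(n-2)<p$, and pairwise nonparallel unit vectors $\xi_1,\dots,\xi_n\in\R^2$. Identify $t\in\R^n$ with the matrix whose $i$th row is $t_i\xi_i$. This matrix has rank at most one exactly when $t$ lies on a coordinate axis.

Let $a>1$. For $0\le i\le n$ let $X_i=(a,\dots,a,1,\dots,1)$, with $i$ entries equal to $a$. For $i\ge1$ let $Z_i$ be obtained from $X_i$ by changing its $i$th entry to $3-n$. Then $X_i-Z_i$ has rank one, and
$$
X_{i-1}=\kappa X_i+(1-\kappa)Z_i,\qquad\kappa=\frac{n-2}{a+n-3}.
$$
The function $\log(\kappa^na^p)$ vanishes at $a=1$, where its derivative is $p-n/(n-2)>0$. Fix $a>1$ so that $\kappa^na^p>1$.

Let $\Gamma$ be the convex hull of all the $X_i$ and $Z_i$. For each $j$ the functional $\sum_{i\ne j}t_i$ is at least $1$ on $\Gamma$, and it vanishes on the $j$th axis. So $\Gamma$ is at a positive distance from the matrices of rank at most one. Let $K$ be the cone generated by a sufficiently small closed convex neighborhood of $\Gamma$ in $\R^{n\times2}$. It is closed, convex and pointed, it contains no matrix of rank one, and its interior contains $\Gamma$.

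Since $X_n=aX_0$, we may run through the $n$ splittings $m$ times in succession. The result is a laminate with barycenter $X_0$, supported in the interior of $K$, which gives mass at least $\kappa^{nm}$ to $a^mX_0$. Hence there are Lipschitz maps $f_m$ on $\R^2$, equal to $X_0x$ outside $Q$, with $\nabla f_m\in K$ almost everywhere and
$$
\int_Q|\nabla f_m|^p\gtrsim(\kappa^na^p)^m.
$$
On the other hand $\int_Q\nabla f_m=X_0$, so $\int_Q|\nabla f_m|\lesssim1$ by \eqref{nocancel}. By Poincar\'e's inequality the series $f=\sum_mm^{-2}f_m$ converges in $W^{1,1}_{\rm loc}$, and $\nabla f\in K$ almost everywhere. Since $K$ is pointed, $|\nabla f|\gtrsim m^{-2}|\nabla f_m|$ for every $m$. Therefore $\nabla f\notin L^p(Q)$.
\end{proof}

In this example $n\to\infty$ as $p\to1$. We do not know whether, for a fixed operator $\A$, the exponent $p_0$ can always be chosen independently of $K$.

\end{document}
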